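\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[theorem]
\numberwithin{equation}{section}

\newcommand{\pr}{{\rm Pr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Nearly tight bounds for canonical and multicolor Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\it multicolor Ramsey number} $r_k(t)$ is the least $n$ for which every $k$-edge-coloring of $K_n$ has a monochromatic $K_t$.
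The {\it canonical Ramsey number} $ER(t)$ is the least $n$ for which every edge-coloring of $K_n$ has a monochromatic, lexical or rainbow $K_t$.
Passing to a large orderable clique and applying the pigeonhole principle gives $r_k(t)\leq k^{kt}$ and $ER(t)\leq t^{O(t^2)}$.
The best previous lower bounds were $2^{\Omega(kt)}$ (for $t\geq k$) and $2^{\Omega(t^2)}$, the latter due to Lefmann and R\"odl [{\it Combinatorica}, 15 (1995), 85--104].
We show that the upper bounds are close to the truth:
$$r_k(t)\geq 2^{\Omega\left(kt\log k/(\log\log k)^2\right)}\ \mbox{ for all $t\geq k$},\qquad
ER(t)\geq 2^{\Omega\left(t^2\log t/(\log\log t)^2\right)}.$$
In particular, $\log ER(t)=t^2(\log t)^{1-o(1)}$, and the growth constant of $r_k(t)$ as $t\to\infty$ is superexponential in $k$.
The proof uses each color of a product coloring many times, and destroys the resulting large cliques with few additional colors.
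\end{abstract}

\section{Introduction}
\label{sec:intro}

A central task in Ramsey theory is to decide how far the classical greedy arguments are from being optimal.
For integers $k,t\geq 2$, the {\it multicolor Ramsey number} $r_k(t)$ is the least $n$ such that every $k$-edge-coloring of $K_n$ contains a monochromatic $K_t$.
Both upper and lower bounds for Ramsey numbers have been improved recently (see, for example, \cite{BBCGHMST,Bra,CoFe,OAI}).
Even so, when $t\geq k$, the order of magnitude of $\log r_k(t)$ has been known only up to a factor of $\log k$.
All logarithms in this paper are to base 2, except for $\ln$.

The same gap appears when the number of colors is unrestricted.
Following Richer~\cite{Ric}, an edge-colored $K_s$ is {\it orderable} if its vertices can be listed as $v_1,\ldots,v_s$ so that, for each $i<s$, all edges $v_iv_j$ with $j>i$ have one color $c_i$.
It is {\it lexical} if such a list exists with $c_1,\ldots,c_{s-1}$ distinct, and it is {\it rainbow} if no two edges share a color.
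Erd\H{o}s and Rado~\cite{ErRa} proved that the following number is finite.

\begin{definition}\label{def:ER}
{\rm The {\it canonical Ramsey number} $ER(t)$ is the least $n$ such that every edge-coloring of $K_n$, with arbitrarily many colors, contains a monochromatic, a lexical or a rainbow $K_t$.}
\end{definition}

Orderable cliques give upper bounds for both numbers.
Let $r'_k(s)$ be the least $n$ that forces an orderable $K_s$ in every $k$-edge-coloring of $K_n$.
Let $CR(s,t)$ be the least $n$ that forces an orderable $K_s$ or a rainbow $K_t$ in every edge-coloring of $K_n$.
Li~\cite{Li} recently studied $r'_2(s)$, which is the Ramsey number for induced threshold graphs, determined $CR(s,3)$, and proposed the $k$-color versions of these problems.
Repeatedly passing to a largest monochromatic neighborhood shows that $r'_k(s)\leq k^{s-1}$, and Araujo and Peng~\cite{ArPe} proved that $CR(s,t)\leq (Ct^3/\ln t)^{s-2}$ for an absolute constant $C$.
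Applying the pigeonhole principle to $c_1,\ldots,c_{s-1}$, we get
\begin{equation}\label{eq:upper}
r_k(t)\leq r'_k\big(k(t-2)+2\big)\leq k^{kt}
\quad\mbox{and}\quad
ER(t)\leq CR\big((t-2)^2+2,\,t\big)\leq t^{O(t^2)}.
\end{equation}
In this paper, we ask how much is lost in~(\ref{eq:upper}).

For canonical Ramsey numbers, Lefmann and R\"odl~\cite{LeRo} proved in 1995 that
$$2^{\Omega(t^2)}\leq ER(t)\leq 2^{O(t^2\log t)}.$$
Since then only the implied constants have been improved; see~\cite{ArPe,GHMS} for recent accounts.
Our first result reduces the gap in the exponent from $\log t$ to $(\log\log t)^2$, in favor of the upper bound.
Write
$$\psi(m)=\frac{\log m}{(\log\log m)^2}.$$

\begin{theorem}\label{thm:ER}
There is an absolute constant $\gamma>0$ such that $ER(t)\geq 2^{\gamma t^2\psi(t)}$ for all sufficiently large $t$.
Consequently, $\log ER(t)=t^2(\log t)^{1-o(1)}$.
\end{theorem}

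The same lower bound holds in the original setting of Erd\H{o}s and Rado, where the vertex order is prescribed.

For multicolor Ramsey numbers, the product construction of Lefmann~\cite{Lef} gives $r_k(t)\geq 2^{\Omega(kt)}$.
The constant in the exponent was improved by Conlon and Ferber~\cite{CoFe}, Wigderson~\cite{Wig}, Sawin~\cite{Saw} and others.
The current record is the bound $r_k(t)=\Omega\big(2^{(k-1)t/2}\big)$ of Brada\v{c}~\cite{Bra} for fixed $k\geq3$.
The upper bound in~(\ref{eq:upper}) was improved by a factor $e^{-\Omega_k(t)}$ in~\cite{BBCGHMST}, which does not change the order of its logarithm.
For triangles, OpenAI~\cite{OAI} recently proved that $r_k(3)\geq k^{(1/3-o(1))k}$.
Taking powers of that coloring yields $r_k(t)\geq k^{\Omega(k\log t)}$, which is weaker than Lefmann's bound when $t\geq k$.
Our second result gives a superexponential lower bound with the correct dependence on $t$.

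\begin{theorem}\label{thm:multi}
There are absolute constants $\gamma>0$ and $m_0$ such that, whenever $m=\min\{k,t\}\geq m_0$,
$$r_k(t)> 2^{\gamma kt\,\psi(m)}.$$
Consequently, $\log r_k(t)=kt(\log k)^{1-o(1)}$ as $k\to\infty$, uniformly in $t\geq k$.
\end{theorem}

Theorem~\ref{thm:multi} applies in particular when $k$ is a large constant and $t\to\infty$.
It shows that there is no absolute constant $C$ with $\liminf_{t\to\infty}r_k(t)^{1/t}\leq C^k$ for all $k$.

We also obtain an off-diagonal form of Theorem~\ref{thm:ER}.
Let $ER(t_1,t_2,t_3)$ be the least $n$ that forces a monochromatic $K_{t_1}$, a lexical $K_{t_2}$ or a rainbow $K_{t_3}$.
Gvozdi\'c, Hunter, Milojevi\'c and Sudakov~\cite{GHMS} showed that $ER(t_1,t_2,t_3)\leq t_3^{4t_1t_2}$, and that this is tight up to a constant in the exponent when $t_2\geq 4$ and $t_3\geq t_1^{1+\varepsilon}$.
The following corollary shows that it is nearly tight whenever $t_3$ is at most polynomial in $\min\{t_1,t_2\}$.

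\begin{corollary}\label{cor:off}
There is an absolute constant $\gamma>0$ such that $ER(t_1,t_2,t_3)\geq 2^{\gamma t_1t_2\psi(m)}$ whenever $m=\min\{t_1,t_2,t_3\}$ is sufficiently large.
\end{corollary}

Our coloring builds on three earlier ideas.
The starting point is the product coloring of~\cite{Lef}.
Superimposing blow-ups of sparse graphs without large cliques goes back to Alon and R\"odl~\cite{AlRo}, and was used for diagonal Ramsey numbers in~\cite{Saw,Wig}.
Step~2 of the coloring adapts the guessing device of the triangle construction in~\cite{OAI}, which is related to hat guessing~\cite{ABST}.
The new ingredient is a way to use each color of the product about $\log k$ times while its clique number grows only by a constant factor.

The paper is arranged as follows.
Section~\ref{sec:pre} contains notation and some standard tools.
In Section~\ref{sec:multi}, we construct the coloring and prove Theorem~\ref{thm:multi}.
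In Section~\ref{sec:canon}, we deduce Theorem~\ref{thm:ER} and Corollary~\ref{cor:off}.
Section~\ref{sec:conclu} discusses what remains open.

\section{Preliminaries}
\label{sec:pre}

We write $[n]=\{1,\ldots,n\}$.
A {\it run} of a word is a maximal interval on which the word is constant.
A function $\Pi$ of two variables is {\it symmetric} if $\Pi(x,y)=\Pi(y,x)$.
A random function, or random symmetric function, is always chosen uniformly.

We use the following two classical results.

\begin{theorem}{\normalfont (\cite{Erd})}\label{thm:Erdos}
For every integer $z\geq 2$, there is a $2$-edge-coloring of $K_{2^z}$ with no monochromatic $K_{2z}$.
\end{theorem}

\begin{lemma}{\normalfont (Chernoff's bound; see \cite[Appendix~A]{AlSp})}\label{le:Chernoff}
If $X$ is a sum of independent Bernoulli random variables and has mean $\mu$, then $\pr[X\leq \mu/2]\leq e^{-\mu/8}$.
\end{lemma}

Given edge-colorings $\chi_1,\ldots,\chi_d$ of complete graphs on $V_1,\ldots,V_d$, with pairwise disjoint color sets, their {\it lexicographic product} is the following coloring of the complete graph on $V_1\times\cdots\times V_d$.
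The edge $xy$ gets the color $\chi_i(x_iy_i)$, where $i$ is the first index with $x_i\neq y_i$.

\begin{fact}\label{fa:product}
If a clique in a lexicographic product is monochromatic or rainbow, then it is a copy of a clique in one of the factors, with the same colors.
\end{fact}

\pf
Let $i$ be the first coordinate on which the clique is not constant.
Suppose that two of its vertices $x,x'$ agree in this coordinate, and choose a vertex $y$ of the clique with $y_i\neq x_i$.
Then $xy$ and $x'y$ have the same color, while $xx'$ has a color from a later factor.
This is impossible in either case, so the clique projects injectively to $V_i$.
\done

Let $\pi_1,\ldots,\pi_h$ be maps defined on a set $X$, and let $x_1,\ldots,x_M$ be distinct elements of $X$.
A pair $(i,a)\in[M]\times[h]$ is a {\it repeat} if $\pi_a(x_i)=\pi_a(x_{i'})$ for some $i'<i$.
For fixed $a$, the values $\pi_a(x_i)$ for which $(i,a)$ is not a repeat are pairwise distinct.

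\begin{lemma}\label{le:hash}
Let $X$ be a finite set, and let $h,\theta,M$ be positive integers with $\theta>100$, $M\leq 2^{\theta/2}$ and $h\theta\geq 100\log|X|$.
Then there are maps $\pi_1,\ldots,\pi_h\colon X\to\{0,1\}^{\theta}$ such that every sequence of $M$ distinct elements of $X$ has at most $hM/25$ repeats.
\end{lemma}

\pf
Choose the maps independently at random.
Fix a sequence, and reveal the values $\pi_a(x_i)$ in increasing order of $i$.
Given the earlier values, each pair is a repeat with probability at most $M2^{-\theta}\leq 2^{-\theta/2}$.
Hence a given set of more than $hM/25$ pairs consists of repeats with probability at most $2^{-\theta hM/50}$.
There are at most $2^{hM}$ sets of pairs and at most $|X|^M\leq 2^{\theta hM/100}$ sequences.
The probability of failure is therefore at most $2^{hM(1-\theta/100)}<1$.
\done

The next lemma is a standard fact about zero-error list decoding (see~\cite{CRRS}), and a statement of this kind underlies the guessing arguments in~\cite{ABST,OAI}.

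\begin{lemma}\label{le:list}
Let $\mathcal X$ be a finite set, and let $H\geq2$, $W$ and $\nu$ be positive integers with $W\geq 2H\ln H$ and $\nu\geq 2H\ln|\mathcal X|$.
Then there are maps $f_1,\ldots,f_\nu\colon\mathcal X\to[H]$ such that, for every $\mathbf s=(s_1,\ldots,s_\nu)\in[H]^\nu$, the set
$$\Xi(\mathbf s)=\{\xi\in\mathcal X\colon\, f_i(\xi)\neq s_i \mbox{ for all } i\in[\nu]\}$$
has at most $W$ elements.
\end{lemma}

\pf
For independent random maps, the probability of failure is at most
$$H^\nu|\mathcal X|^{W+1}e^{-\nu(W+1)/H}.$$
This is less than 1, since $\nu\ln H<\frac{\nu(W+1)}{2H}$ and $(W+1)\ln|\mathcal X|\leq\frac{\nu(W+1)}{2H}$.
\done

\section{Results on multicolor Ramsey numbers}
\label{sec:multi}

Throughout this section, $J\geq 10$ is an integer and
\begin{equation}\label{eq:par1}
L=2^J,\quad H=2^L,\quad W=H^2,\quad Q=H^5,\quad w=H^6,\quad F=H^{7J},\quad P=H^{8J}.
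\end{equation}
Theorem~\ref{thm:multi} will follow from the next result.

\begin{theorem}\label{thm:construction}
Let $z\geq P^3$ be a multiple of $P^2$.
The complete graph on $2^{LWPz}$ vertices has an edge-coloring with at most $300JWP$ colors and no monochromatic $K_{12z}$.
\end{theorem}

We first describe the idea.
In Lefmann's product, a vertex is a sequence of coordinates, each taking $2^z$ values, and each coordinate has its own pair of colors.
We instead let $L$ coordinates, which we call a track, share one pair of colors.
A monochromatic clique may then look like a tree of depth $L$ with nearly $2z$ branches at every node.
To prevent this, we give most edges other colors, so that the surviving trees have almost all their leaves attached to a single node.

Two different devices are needed.
Colors of Type~2 ensure that no node has many branches which branch again.
Colors of Type~3 deal with nodes whose branches are few but large.
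Colors of Type~1 take the pairs for which too few colors of Type~2 are available, and the shared colors are those of Type~4.

Section~\ref{subsec:maps} fixes some auxiliary maps and Section~\ref{subsec:coloring} defines the coloring.
We bound the monochromatic cliques in Sections~\ref{subsec:123} and~\ref{subsec:4}, and complete the proofs in Section~\ref{subsec:finish}.

\subsection{Auxiliary maps}
\label{subsec:maps}

Fix $z$ as in Theorem~\ref{thm:construction}, and put
\begin{equation}\label{eq:par2}
h=\frac{100WP}{L},\quad \nu=\frac{h}{4H},\quad \theta=\frac{zL}{P},\quad \theta'=\frac{zL}{2WP},\quad D=\frac{2Wz}{F},\quad T=\frac{wz}{P}.
\end{equation}
For $j\in[J]$, put $h_j=2^{j+1}h$.
All these numbers are integers, and so is $T/w$.
We have $2T\leq z$ and $\theta\geq\theta'\geq z/P^2\geq z^{1/3}$.
As $z\geq P^3$ is large, it follows that $\theta'>100$ and $2^{\theta'/2}\geq z$.

Let $\FF$ be the field with $2^z$ elements.
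Let $\chi_0$ be a $2$-edge-coloring of the complete graph on $\FF$ given by Theorem~\ref{thm:Erdos}.
Let $\Sigma\subseteq\FF^{2W}$ consist of the evaluations of the polynomials of degree less than $W$ at $2W$ fixed distinct points.
We call the elements of $\Sigma$ {\it letters}, and write $\sigma(c)$ for the $c$-th coordinate of a letter $\sigma$.
Then $|\Sigma|=2^{Wz}$, and distinct letters differ in more than $W$ coordinates.

The first three lemmas are used for the colors of Types~1 and~2.

\begin{lemma}\label{le:rich}
There are maps $\alpha_a\colon\Sigma\to\{0,1\}^\theta$ and graphs $G_a$ on $\{0,1\}^\theta$, for $a\in[h]$, with the following properties.
\begin{itemize}
\item[{\rm (i)}] No $G_a$ contains a clique on $4z/P$ vertices.
\item[{\rm (ii)}] Call a pair of distinct letters $\sigma,\tau$ {\rm poor} if $\alpha_a(\sigma)\alpha_a(\tau)\in E(G_a)$ for fewer than $\nu$ values of $a$. There are no $z$ letters all of whose pairs are poor.
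\end{itemize}
\end{lemma}

\pf
Since $h\theta=100\log|\Sigma|$, we may take the maps $\alpha_a$ from Lemma~\ref{le:hash} with $M=z$.
Let the $G_a$ be independent random graphs with edge probability $1/H$.
Put $m=4z/P$, so that $2^\theta=H^{m/4}$ and $m\geq P^2\geq h$.
Then (i) fails with probability at most
$$hH^{m^2/4-m(m-1)/2}=hH^{-m(m-2)/4}<\tfrac12.$$

Fix distinct letters $\sigma_1,\ldots,\sigma_z$.
Consider the triples $(i,i',a)$ with $i<i'$ for which neither $(i,a)$ nor $(i',a)$ is a repeat.
There are at least $h\binom z2-\frac{hz}{25}(z-1)\geq\frac h2\binom z2$ of them.
For these triples, the events $\alpha_a(\sigma_i)\alpha_a(\sigma_{i'})\in E(G_a)$ are independent, and each has probability $1/H$.
The expected number that occur is $\mu\geq 2\nu\binom z2$.
If all pairs of the $z$ letters are poor, then fewer than $\mu/2$ occur.
Since $\nu\geq 32W$, we have $\mu/8\geq 2Wz^2$.
By Lemma~\ref{le:Chernoff}, (ii) fails with probability at most $2^{Wz^2}e^{-2Wz^2}<\frac12$.
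\done

Let $\mathcal A=(\{0,1\}^\theta)^P$, so that $|\mathcal A|=H^z$.

\begin{lemma}\label{le:runs}
There is a map $\Gamma\colon\mathcal A\times\mathcal A\to[H]$ such that, for all distinct $A_1,\ldots,A_{12z}\in\mathcal A$, at least one of the words
$$\Gamma(A_i,A_{i+1}),\ \Gamma(A_i,A_{i+2}),\ \ldots,\ \Gamma(A_i,A_{12z})\qquad(1\leq i<12z)$$
has more than $4z$ runs.
\end{lemma}

\pf
Choose $\Gamma$ at random and put $M=12z$.
At most $2^mH^{4z}$ words in $[H]^m$ have at most $4z$ runs.
For a fixed sequence, the $\binom M2$ entries of the words are independent.
Hence the probability of failure is at most
$$H^{zM}H^{4zM}(2/H)^{\binom M2}\leq H^{M(5z-0.45(M-1))}<1,$$
where we used $2/H\leq H^{-0.9}$.
\done

\begin{lemma}\label{le:finger}
There are maps $\eta_\tau\colon\FF^L\to\{0,1\}^F$, for $\tau\in\Sigma$, with the following property.
For all distinct letters $\tau_1,\ldots,\tau_D$ and all $2D$ distinct vectors $\lambda_1,\lambda'_1,\ldots,\lambda_D,\lambda'_D\in\FF^L$, we have $\eta_{\tau_{i'}}(\lambda_i)\neq\eta_{\tau_{i'}}(\lambda'_i)$ for some $i,i'\in[D]$.
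\end{lemma}

\pf
For independent random maps, the probability of failure is at most
$$2^{WzD}\,2^{2LzD}\,2^{-FD^2}=2^{zD(2L-W)}<1.$$
\done

Let $\mathcal X=(\{0,1\}^F)^{2W}$.
We have $W\geq 2H\ln H$ and $\nu\geq P\geq 4HWF\geq 2H\ln|\mathcal X|$.
Thus we may fix maps $f_1,\ldots,f_\nu\colon\mathcal X\to[H]$ and the sets $\Xi(\mathbf s)$ as in Lemma~\ref{le:list}.

The remaining maps are used for the colors of Type~3.
For each $j\in[J]$, we have $h_jzL\geq 100\log|\Sigma^{2^{j-1}P}|$.
By Lemma~\ref{le:hash} with $M=2$, there are maps
$$\varphi_{j,a}\colon\Sigma^{2^{j-1}P}\to\{0,1\}^{zL}\qquad(a\in[h_j])$$
such that
\begin{equation}\label{eq:phi}
\mbox{any two distinct elements have the same image for fewer than $h_j/2$ values of $a$.}
\end{equation}

\begin{lemma}\label{le:cover}
For each $j\in[J]$, there are maps $\pi_{j,a}\colon\FF^{2^j}\to\{0,1\}^{\theta'}$ and symmetric maps $\Pi_{j,a}\colon\{0,1\}^{\theta'}\times\{0,1\}^{\theta'}\to[Q]$, for $a\in[h_j]$, with the following property.
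Let $U_1,\ldots,U_{T/w},Y$ be pairwise disjoint subsets of $\FF^{2^j}$ with $|U_i|=w$ for all $i$ and $|Y|=T$.
Then there exist $i$ and $y\in Y$ such that
\begin{equation}\label{eq:cover}
\big\{\Pi_{j,a}\big(\pi_{j,a}(u),\pi_{j,a}(y)\big)\colon\, u\in U_i\big\}=[Q]
\end{equation}
for more than $h_j/2$ values of $a$.
\end{lemma}

\pf
Since $h_j\theta'=100\cdot2^jz$, we may take the maps $\pi_{j,a}$ from Lemma~\ref{le:hash} with $M=2T$.
Let the $\Pi_{j,a}$ be independent random symmetric maps.
Fix $U_1,\ldots,U_{T/w},Y$, and list their $2T$ elements in any order.
There are at most $2h_jT/25$ repeats.

Let $Z=h_jT^2/w$ be the number of triples $(i,y,a)\in[T/w]\times Y\times[h_j]$.
Call a triple {\it spoiled} if $y$ gives a repeat at $a$, or if more than $w/2$ elements of $U_i$ do.
At most $2Z/25$ triples are spoiled for the first reason and at most $4Z/25$ for the second.
So fewer than $Z/4$ triples are spoiled.

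For an unspoiled triple, consider the values $\Pi_{j,a}(\pi_{j,a}(u),\pi_{j,a}(y))$ for those $u\in U_i$ that do not give a repeat at $a$.
There are at least $w/2$ of them.
Taken over all unspoiled triples, these values are independent and uniform in $[Q]$.
The values belonging to one triple miss some element of $[Q]$ with probability at most
$$Q(1-1/Q)^{w/2}\leq H^5e^{-H/2}\leq 2^{-8}.$$
If the conclusion fails for the given sets, then (\ref{eq:cover}) fails for at least $Z/2$ triples, and hence for at least $Z/4$ unspoiled triples.
This has probability at most $2^Z\cdot2^{-8Z/4}=2^{-Z}$.

Finally, there are at most $2^{2^{j+1}zT}$ choices for the sets, while $Z=2^{j+1}zT\cdot h/P>2^{j+1}zT$.
The lemma follows from the union bound.
\done

A {\it position} is a pair $(p,\ell)\in[L]\times[P]$, and $p$ is its {\it period}.
Positions are ordered lexicographically.

\begin{lemma}\label{le:psi}
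For each $j\in[J]$ and $a\in[h_j]$, there is a symmetric map $\Psi_{j,a}\colon\{0,1\}^{zL}\times\{0,1\}^{zL}\to[Q]$ for which the following data, with $M=3z$, do not exist:
\begin{itemize}
\item distinct strings $\omega_1,\ldots,\omega_M\in\{0,1\}^{zL}$,
\item strings $\rho_i(\ell,c)\in\{0,1\}^{\theta'}$ for $i\in[M]$, $\ell\in[P]$ and $c\in[2W]$, and
\item positions $d_1,\ldots,d_{M-1}$,
\end{itemize}
such that for all $i<i'$, writing $(p,\ell)=\min\{d_i,\ldots,d_{i'-1}\}$, we have
$$\Psi_{j,a}(\omega_i,\omega_{i'})\in\big\{\Pi_{j,a}\big(\rho_i(\ell,c),\rho_{i'}(\ell,c)\big)\colon\, c\in[2W]\big\}.$$
\end{lemma}

\pf
Choose $\Psi_{j,a}$ at random.
Since $2WP\theta'=zL$, there are at most $(H^{2z}LP)^M$ choices for the data.
For fixed data, the $\binom M2$ conditions are independent, and each holds with probability at most $2W/Q\leq H^{-2}$.
Thus the probability of failure is at most
$$(H^{2z}LP)^MH^{-M(M-1)}=(LPH^{1-z})^M<1.$$
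\done

\subsection{The coloring}
\label{subsec:coloring}

The vertex set is $V=\Sigma^{[L]\times[P]}$, so $|V|=2^{LWPz}$.
We write $x_{p,\ell}$ for the letter of $x\in V$ at position $(p,\ell)$.
Two distinct vertices {\it split} at the first position where they differ.
Fix linear orders on $\Sigma$ and $\mathcal X$, and order $V$ lexicographically.

For $0\leq j\leq J$, a {\it $j$-block} is a set of periods of the form $\{(i-1)2^j+1,\ldots,i2^j\}\subseteq[L]$.
If $j\geq1$, then a $j$-block $B$ is the union of two $(j-1)$-blocks, its first half $B^-$ and its second half $B^+$.
For $x\in V$, we use the following notation.
\begin{itemize}
\item $x|B^-\in\Sigma^{2^{j-1}P}$ lists all letters of $x$ in the periods of $B^-$.
\item $x[B,\ell,c]=(x_{p,\ell}(c))_{p\in B}\in\FF^{2^j}$, for $\ell\in[P]$ and $c\in[2W]$. For $B=[L]$, we write $x[\ell,c]$ and call this vector a {\it track} of $x$.
\item $A_{p,a}(x)=(\alpha_a(x_{p,1}),\ldots,\alpha_a(x_{p,P}))\in\mathcal A$, for $p\in[L]$ and $a\in[h]$.
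\end{itemize}

Let $x<y$ be vertices that split at $(p,\ell)$, and put $\sigma=x_{p,\ell}$ and $\tau=y_{p,\ell}$.
The edge $xy$ is colored by the first of the following steps that assigns it a color.
If a step offers several colors, any one of them may be taken.
The first entry of a color is its {\it type}.

\medskip
\noindent{\bf Step 1.}
If the pair $\sigma,\tau$ is poor, assign the color $(1,p,\ell)$.

\medskip
\noindent{\bf Step 2.}
Let $a_1<\cdots<a_\nu$ be the $\nu$ smallest values of $a$ with $\alpha_a(\sigma)\alpha_a(\tau)\in E(G_a)$.
Define $\mathbf s\in[H]^\nu$ and the {\it fingerprint} $\xi\in\mathcal X$ of the edge by
$$s_i=\Gamma\big(A_{p,a_i}(x),A_{p,a_i}(y)\big),\qquad
\xi=\big(\eta_\tau(x[\ell,1]),\ldots,\eta_\tau(x[\ell,2W])\big).$$
If $f_i(\xi)=s_i$ for some $i$, assign the color $(2,p,a_i)$.

Otherwise $\xi\in\Xi(\mathbf s)$.
Say that $\xi$ is the $q$-th smallest element of this set, so $q\leq W$.
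Let $c$ be the $q$-th smallest coordinate in which $\sigma$ and $\tau$ differ.
We say that the edge {\it selects} $c$.

\medskip
\noindent{\bf Step 3.}
Suppose that there are $j\in[J]$, a $j$-block $B$ with $p\in B^-$, and $a\in[h_j]$ such that $\varphi_{j,a}(x|B^-)\neq\varphi_{j,a}(y|B^-)$ and
\begin{equation}\label{eq:step3}
\Psi_{j,a}\big(\varphi_{j,a}(x|B^-),\varphi_{j,a}(y|B^-)\big)
=\Pi_{j,a}\big(\pi_{j,a}(x[B,\ell,c]),\pi_{j,a}(y[B,\ell,c])\big).
\end{equation}
Then assign the color $(3,B,a)$.
Note that this condition is symmetric in $x$ and $y$.

\medskip
\noindent{\bf Step 4.}
Assign the color $(4,\ell,c,\varepsilon)$, where $\varepsilon$ is the color of the edge $\sigma(c)\tau(c)$ under $\chi_0$.

\medskip
Every edge receives a color.
A color of Type~4 does not record the period $p$, and this is where colors are saved.
The total number of colors is at most
\begin{equation}\label{eq:colors}
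LP+Lh+\sum_{j=1}^J\frac{L}{2^j}h_j+4WP=LP+100WP+200JWP+4WP\leq300JWP.
\end{equation}

\subsection{Cliques of Types 1, 2 and 3}
\label{subsec:123}

\begin{lemma}\label{le:123}
There is no monochromatic $K_{12z}$ in a color of Type~$1$, $2$ or $3$.
\end{lemma}

\pf
We treat the three types separately.

\medskip
{\bf Case 1.} The color is $(1,p,\ell)$.

\medskip
The vertices of a clique in this color have distinct letters at $(p,\ell)$, and all pairs of these letters are poor.
By Lemma~\ref{le:rich}~(ii), the clique has fewer than $z$ vertices.

\medskip
{\bf Case 2.} The color is $(2,p,a)$.

\medskip
Suppose that $v_1<\cdots<v_{12z}$ form a clique in this color.
Any two of these vertices split at some position $(p,\ell)$, and their letters there are mapped by $\alpha_a$ to adjacent vertices of $G_a$.
In particular, the elements $A_i=A_{p,a}(v_i)$ are distinct.

Fix $i$.
Sort the vertices $v_{i'}$ with $i'>i$ according to the pair $(\ell,\tau)$, where $v_{i'}$ splits from $v_i$ at $(p,\ell)$ and has the letter $\tau$ there.
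Each part consists of the vertices of the clique with a prescribed initial segment, so it is an interval of the sequence $v_{i+1},\ldots,v_{12z}$.
Two vertices from parts with the same $\ell$ and different $\tau$ also split at $(p,\ell)$.
Hence, for fixed $\ell$, the letters $\tau$ that occur are mapped injectively to a clique of $G_a$.
By Lemma~\ref{le:rich}~(i), there are at most $P\cdot4z/P=4z$ parts.

As $v_{i'}$ ranges over one part, the list $a_1,\ldots,a_\nu$ of the edge $v_iv_{i'}$ does not change.
Its fingerprint $\xi$ does not change either, since $\xi$ depends only on $v_i$, $\ell$ and $\tau$.
If $a=a_g$ in this list, then $\Gamma(A_i,A_{i'})=f_g(\xi)$ throughout the part.
Thus, for every $i$, the word $\Gamma(A_i,A_{i+1}),\ldots,\Gamma(A_i,A_{12z})$ has at most $4z$ runs.
This contradicts Lemma~\ref{le:runs}.

\medskip
{\bf Case 3.} The color is $(3,B,a)$, where $B$ is a $j$-block.

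\medskip
Suppose that $v_1<\cdots<v_{3z}$ form a clique in this color.
Put
$$\omega_i=\varphi_{j,a}(v_i|B^-),\qquad\rho_i(\ell,c)=\pi_{j,a}(v_i[B,\ell,c]),$$
and let $d_i$ be the position at which $v_i$ and $v_{i+1}$ split.
By Step~3, the $\omega_i$ are distinct.
Since the order is lexicographic, $v_i$ and $v_{i'}$ split at $\min\{d_i,\ldots,d_{i'-1}\}$ whenever $i<i'$.
Equality~(\ref{eq:step3}) now shows that these are data of the kind excluded by Lemma~\ref{le:psi}, a contradiction.
\done

\subsection{Cliques of Type 4}
\label{subsec:4}

Fix a color $(4,\ell,c,\varepsilon)$.
In this subsection, a {\it clique} is a set of vertices all of whose edges have this color.
Every edge $xy$ of a clique selects $c$.
Its ends split at $(p,\ell)$ for some period $p$, and $x_{p,\ell}(c)\neq y_{p,\ell}(c)$.

A clique is {\it confined} to a block $B$ if all its pairs split in periods of $B$.
It is {\it flat} if it is confined to a $0$-block, that is, to a single period $p$.
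The values $x_{p,\ell}(c)$ on a flat clique are distinct and form a monochromatic clique of $\chi_0$.
Hence
\begin{equation}\label{eq:flat}
\mbox{every flat clique has fewer than $2z$ vertices.}
\end{equation}
The {\it defect} of a clique is the least number of vertices whose deletion leaves a flat clique.
Let $\Delta_j$ be the largest defect of a clique confined to a $j$-block.
Then $\Delta_0=0$.

\begin{lemma}\label{le:defect}
For every $j\in[J]$, we have $\Delta_j\leq(w+1)\Delta_{j-1}+2wD+4T$.
\end{lemma}

\pf
Let $K$ be a clique confined to a $j$-block $B$.
Its vertices agree in all periods before $B$, and the vectors $x[B,\ell,c]$ with $x\in K$ are distinct.
Therefore the tracks $x[\ell,c]$ with $x\in K$ are also distinct.

Partition $K$ into {\it classes} according to the value of $x|B^-$.
Vertices in different classes split in $B^-$.
Vertices in the same class agree in every period up to the end of $B^-$, so each class is confined to $B^+$.

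\begin{claim}\label{cl:many}
Fewer than $\Delta_{j-1}+2D$ classes have two or more vertices.
\end{claim}

\begin{proof}
Suppose not, and choose one vertex from each such class.
The chosen vertices form a clique confined to $B^-$.
This clique contains a flat clique $x_1<\cdots<x_{2D}$, whose pairs all split at one position $(p,\ell)$ with $p\in B^-$.
For $i\in[D]$, let $x'_i\neq x_i$ be a vertex in the class of $x_i$, and let $\tau_i$ be the letter of $x_{D+i}$ at $(p,\ell)$.
The letters $\tau_1,\ldots,\tau_D$ are distinct.

Fix $i,i'\in[D]$ and put $y=x_{D+i'}$.
The vertices $x_i$ and $x'_i$ agree in all periods up to and including $p$.
So both are smaller than $y$, both split from $y$ at $(p,\ell)$, and they have the same letter there.
Moreover, $A_{p,a}(x_i)=A_{p,a}(x'_i)$ for every $a\in[h]$.
It follows that Step~2 produces the same vector $\mathbf s$ for the edges $x_iy$ and $x'_iy$.

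Both edges select $c$, so their fingerprints occupy the same place in the ordered set $\Xi(\mathbf s)$.
Thus the fingerprints are equal.
Comparing their $c$-th entries gives
$$\eta_{\tau_{i'}}(x_i[\ell,c])=\eta_{\tau_{i'}}(x'_i[\ell,c]).$$
This holds for all $i,i'\in[D]$, which contradicts Lemma~\ref{le:finger}.
\end{proof}

\begin{claim}\label{cl:few}
Let $U$ be a union of classes.
If $U$ contains $T/w$ disjoint sets of size $w$, each lying within one class, then $|K\setminus U|<T$.
\end{claim}

\begin{proof}
Let $U_1,\ldots,U_{T/w}$ be these sets, and suppose that $Y\subseteq K\setminus U$ has size $T$.
Apply Lemma~\ref{le:cover} to their images under the injective map $x\mapsto x[B,\ell,c]$.
We obtain $i$ and $y\in Y$ such that
$$\big\{\Pi_{j,a}\big(\pi_{j,a}(u[B,\ell,c]),\pi_{j,a}(y[B,\ell,c])\big)\colon\, u\in U_i\big\}=[Q]$$
for more than $h_j/2$ values of $a$.
All $u\in U_i$ have the same restriction $u|B^-$, and it differs from $y|B^-$.
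By~(\ref{eq:phi}), one of these values of $a$ also satisfies $\varphi_{j,a}(u|B^-)\neq\varphi_{j,a}(y|B^-)$.

For this $a$, consider Equality~(\ref{eq:step3}) for the pairs $u,y$ with $u\in U_i$.
Its left-hand side does not depend on $u$, while its right-hand side takes every value in $[Q]$.
Hence it holds for some $u\in U_i$.
The edge $uy$ selects $c$, and its ends split at $(p,\ell)$ for some $p\in B^-$.
So this edge would have been colored in Step~3, a contradiction.
\end{proof}

We now bound the defect of $K$.
Call a class {\it large} if it has at least $w$ vertices.
A large class with $m$ vertices contains $\lfloor m/w\rfloor\geq m/(2w)$ disjoint sets of size $w$.

\medskip
{\bf Case 1.} Some class has at least $T$ vertices.

\medskip
By Claim~\ref{cl:few}, fewer than $T$ vertices of $K$ lie outside this class.
The class is confined to $B^+$, so the defect of $K$ is at most $T+\Delta_{j-1}$.

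\medskip
{\bf Case 2.} Every class has fewer than $T$ vertices, and the large classes contain at least $2T$ vertices in total.

\medskip
Some union $U$ of large classes satisfies $2T\leq|U|<3T$.
It contains $T/w$ disjoint sets of size $w$, each within one class.
By Claim~\ref{cl:few}, we have $|K|<4T$, so the defect of $K$ is less than $4T$.

\medskip
{\bf Case 3.} The large classes contain fewer than $2T$ vertices in total.

\medskip
By Claim~\ref{cl:many}, the classes with at least $2$ and fewer than $w$ vertices contain at most $w(\Delta_{j-1}+2D)$ vertices in total.
The classes with one vertex together form a clique confined to $B^-$, whose defect is at most $\Delta_{j-1}$.
Hence the defect of $K$ is at most $2T+w(\Delta_{j-1}+2D)+\Delta_{j-1}$.

\medskip
In each case, the defect is at most $(w+1)\Delta_{j-1}+2wD+4T$.
\done

\begin{corollary}\label{cor:4}
There is no monochromatic $K_{3z}$ in a color of Type~$4$.
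\end{corollary}

\pf
By~(\ref{eq:par2}), we have $2wD+4T\leq8wWz/F$.
Lemma~\ref{le:defect} and~(\ref{eq:par1}) then give
$$\Delta_J\leq(2w)^J\cdot\frac{8wWz}{F}=\frac{8L}{H^{J-8}}\,z\leq z.$$
Every clique is confined to the $J$-block $[L]$.
By~(\ref{eq:flat}), it has fewer than $2z+\Delta_J\leq3z$ vertices.
\done

\subsection{Proofs of Theorems~\ref{thm:construction} and~\ref{thm:multi}}
\label{subsec:finish}

\noindent{\bf Proof of Theorem~\ref{thm:construction}.}
The coloring in Section~\ref{subsec:coloring} has $2^{LWPz}$ vertices.
By Inequality~(\ref{eq:colors}), it uses at most $300JWP$ colors.
By Lemma~\ref{le:123} and Corollary~\ref{cor:4}, it has no monochromatic $K_{12z}$.
\done

\noindent{\bf Proof of Theorem~\ref{thm:multi}.}
Let $J$ be the largest integer with $25J2^J\leq\log m$.
If $m_0$ is large enough, then $J\geq10$.
With the notation of~(\ref{eq:par1}), we have $H^{25J}\leq m$.
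Hence $k_0=300JWP$ satisfies $k_0\leq H^{9J}\leq k$, and $t\geq H^{25J}\geq24P^3$.
Let $z$ be the largest multiple of $P^2$ with $12z\leq t$.
Then $z\geq t/24\geq P^3$.

Take the lexicographic product of $\lfloor k/k_0\rfloor\geq k/(2k_0)$ copies of the coloring in Theorem~\ref{thm:construction}, with disjoint color sets.
It uses at most $k$ colors, and by Fact~\ref{fa:product} it has no monochromatic $K_t$.
Therefore
$$\log r_k(t)>\frac{k}{2k_0}\cdot LWPz\geq\frac{2^J}{14400J}\,kt.$$
The maximality of $J$ gives $100J2^J\geq25(J+1)2^{J+1}>\log m$, and clearly $J\leq\log\log m$.
Thus $2^J/J\geq\psi(m)/100$, and the lower bound holds with $\gamma=10^{-7}$.
The last assertion follows by comparison with~(\ref{eq:upper}).
\done

\section{Results on canonical Ramsey numbers}
\label{sec:canon}

\noindent{\bf Proof of Corollary~\ref{cor:off}.}
Put $k=m-2$.
By Theorem~\ref{thm:multi}, there is a $k$-edge-coloring of a complete graph on at least $2^{\gamma kt_1\psi(k)}$ vertices with no monochromatic $K_{t_1}$.
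Take the lexicographic product of
$$d=\left\lfloor\frac{t_2-2}{k}\right\rfloor\geq\frac{t_2}{4k}$$
copies of this coloring, with disjoint color sets.

The product uses at most $t_2-2$ colors, whereas a lexical $K_{t_2}$ has $t_2-1$ colors.
Each factor uses at most $k<\binom{t_3}{2}$ colors, so no factor has a rainbow $K_{t_3}$.
By Fact~\ref{fa:product}, the product has neither a monochromatic $K_{t_1}$ nor a rainbow $K_{t_3}$.
Hence
$$\log ER(t_1,t_2,t_3)\geq d\gamma kt_1\psi(k)\geq\frac{\gamma}{8}\,t_1t_2\psi(m)$$
for sufficiently large $m$.
\done

\noindent{\bf Proof of Theorem~\ref{thm:ER}.}
Apply Corollary~\ref{cor:off} with $t_1=t_2=t_3=t$.
The last assertion follows by comparison with~(\ref{eq:upper}).
\done

\section{Concluding remarks}
\label{sec:conclu}

We have shown that the bounds~(\ref{eq:upper}), obtained from orderable cliques, give the order of $\log ER(t)$ up to a factor $(\log\log t)^2$, and that of $\log r_k(t)$ for $t\geq k$ up to a factor $(\log\log k)^2$.
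We have not been able to remove these factors.

\begin{problem}\label{prob:tight}
Is $\log r_k(t)=\Theta(kt\log k)$ for all $t\geq k$? Is $\log ER(t)=\Theta(t^2\log t)$?
\end{problem}

A positive answer to the first question would give one to the second, since $ER(t)\geq r_{t-2}(t)$.
Our proof loses a factor $J\approx\log\log k$ in two places.
First, Step~3 needs new colors for each of the $J$ block sizes, as Inequality~(\ref{eq:colors}) shows.
Second, the bound on the defect grows by a factor $w+1$ at each block size, which forces the number of colors to be $H^{\Theta(J)}$.

The construction needs many colors, and we have made no attempt to optimize the constants.
In particular, it gives no information on the two-color problem of Li~\cite{Li}, for which the exponential growth rate is known only to lie between $\sqrt2$ and $2$.

\begin{problem}\label{prob:two}
Does $r'_2(s)^{1/s}$ converge as $s\to\infty$, and if so, what is its limit?
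\end{problem}

\end{document}
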